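\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\pd}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
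\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\begin{document}

\title[Reconnection of thin vortex rings]{Nonlinear approximation theorems for the Gross--Pitaevskii equation and reconnection of thin vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth solutions of the Gross--Pitaevskii equation on $\RR^3$ in which two vortex rings with arbitrarily thin cores touch and merge into a single ring. The process takes place in a moving ball. As the core size tends to zero, the energy in this ball never exceeds that of the two rings by more than a constant. The reconnections constructed so far occur below the scale of the core, where the equation is essentially linear. More generally, we show that inside a ball one configuration can evolve into another whenever no energy barrier separates them. A key tool is a global approximation theorem for the nonlinear equation, valid for local solutions of any size on spacetime sets that satisfy a convexity condition. We also prove that the topological condition which suffices for the linear Schr\"odinger equation does not suffice here.
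\end{abstract}

\maketitle

\section{Introduction}

A superfluid whose vortex cores have size $\ep$ is described by the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\pd_tu+\De u+\ep^{-2}(1-|u|^2)u=0\,,\qquad x\in\RR^3\,.
\end{equation}
By a \emph{global solution} we mean a solution with $u-1\in C^\infty(\RR,\cS(\RR^3))$, where $\cS$ is the Schwartz space. Every datum in $1+\cS(\RR^3)$ gives rise to one, by global well-posedness in $1+H^1$ \cite{BS} and persistence of regularity and decay. The energy in a set $\Omega$ and the momentum are
\[
E_\ep(u;\Omega):=\int_\Omega\Big(\frac{|\nabla u|^2}2+\frac{(1-|u|^2)^2}{4\ep^2}\Big)dx\,,\qquad
P(u):=\frac12\int_{\RR^3}\Imag\big((\bar u-1)\nabla u\big)dx\,.
\]
Both $E_\ep(u):=E_\ep(u;\RR^3)$ and $P(u)$ are conserved.

\subsection{Reconnection of thin vortices}

Quantum vortices are the curves on which $u$ vanishes. Those seen to reconnect in experiments \cite{Bewley} and simulations \cite{KL,KKI} are thin, meaning that they are much larger than their cores. This corresponds to the limit $\ep\to0$. In this limit a vortex $\Ga$ of length $L$ has energy $\pi L|\log\ep|$ to leading order, and the vorticity
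\[
Ju:=\tfrac12\curl\Imag(\bar u\nabla u)
\]
approaches $\pi\Ga$. Here an oriented curve is identified with its unit tangent times arclength measure.

The motion of thin vortices that stay apart has been studied for rings \cite{Jerrard,BOS,JSm1} and for nearly parallel filaments \cite{JSm2}. Recently del Pino, Juneman, Musso and Wei \cite{dPJMW} constructed solutions that follow any smooth binormal flow of a closed curve for as long as it remains embedded. None of these results reaches a reconnection. Enciso and Peralta-Salas \cite{EP} did prove that every reconnection pattern is realized by some global solution. However, they shrink the pattern until it is much smaller than the core, which in our units means $\ep\gg1$, and the equation then acts linearly. To our knowledge, no reconnection of thin vortices has been established.

Our main result provides one in the classical setting of two rings that travel side by side \cite{FT}. We need some notation. Let $B$ be the ball of radius $R\geq5$ centered at the origin. Vorticities are compared using
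\[
\|\mu\|_{*,\Omega}:=\sup\Big\{\int Y\cdot\mu:\ Y\in C^\infty_c(\Omega,\RR^3),\ |\nabla Y|\leq1\Big\}\,.
\]
A \emph{cycle} is an integral $1$-current without boundary, that is, a countable sum of oriented closed curves of finite total length. Its \emph{area} is $\frac12\int_\Ga (x_1dx_2-x_2dx_1)$. By \emph{twin rings} we mean two horizontal unit circles in $\overline B$, oriented counterclockwise, that bound disjoint open disks and are exchanged by the reflection $x_1\mapsto-x_1$. Twin rings are either disjoint or tangent.

Let $\Ga_0$ be the twin rings centered at $(\pm2,0,0)$, and let $\Ga_1$ be the horizontal counterclockwise circle of radius $\sqrt2$ centered at the origin. Both have area $2\pi$. We denote by $V_0^\ep$ and $V_1^\ep$ the standard vortex configurations along $\Ga_0$ and $\Ga_1$, given explicitly in \eqref{defV}. Near these curves they coincide, on each normal plane, with the degree-one vortex of core size $\ep$.

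\begin{theorem}\label{T.rings}
Fix $R\geq5$ and $k\geq1$. For all small $\ep>0$ there are a global solution $u_\ep$ of \eqref{GP}, times $0<t_\ep<T_\ep$ and a Lipschitz curve $\xi_\ep:[0,T_\ep]\to\RR^3$ such that $v_\ep(x,t):=u_\ep(x+\xi_\ep(t),t)$ has the following properties.
\begin{enumerate}
\item The functions $v_\ep(0)$ and $v_\ep(T_\ep)$ are $\ep$-close in $C^k(B)$ to $V_0^\ep$ and $V_1^\ep$. Their zero sets in $B$ are exactly $\Ga_0$ and $\Ga_1$, up to diffeomorphisms that are $\ep$-close to the identity in $C^k$.
\item The energy $E_\ep(v_\ep(0);B)$ is $4\pi^2|\log\ep|+O(1)$. For all $t\in[0,T_\ep]$,
\[
E_\ep(v_\ep(t);B)\leq4\pi^2|\log\ep|+C\,,\qquad\|v_\ep(t)-1\|_{L^2(\pd B)}\leq\ep\,,
\]
with $C$ independent of $\ep$.
\item There are cycles $\Ga_\ep(t)\subset\overline B$, of length at most $4\pi$ and area $2\pi$, with
\[
\lim_{\ep\to0}\ \sup_{0\leq t\leq T_\ep}\|Jv_\ep(t)-\pi\Ga_\ep(t)\|_{*,B}=0\,.
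\]
Each $\Ga_\ep(t)$ either consists of twin rings, or contains a loop of length at least $2\pi$ that meets the plane $x_1=0$.
\item For $t\leq t_\ep$ the cycle $\Ga_\ep(t)$ consists of twin rings. For each $r>0$, the energy of $v_\ep(t)$ in the part of $B$ at distance at least $r$ from them is $o(|\log\ep|)$, uniformly in $t\leq t_\ep$. At time $t_\ep$ the two rings are tangent, at a point whose distance to $\pd B$ is at least $2/R$.
\end{enumerate}
\end{theorem}

Thus the rings can neither leave the ball nor shrink away. They stay round, and carry essentially all the energy in the ball, until they touch. At the end there is a single ring.

Let us be clear about what the theorem does not say. The function $u_\ep$ solves the unforced equation in all of space and has finite energy, but our estimates concern only the moving ball. Waves enter and leave this ball, and we control neither the total energy nor the time $T_\ep$. In particular, we do not prove that an isolated pair of thin rings reconnects on its own. Also, at intermediate times we describe the vorticity and not the zero set.

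When two cores overlap there is no small parameter, and no model solution is known. Our proof never describes this stage. It relies instead on the following principle, in which $\ep$ is fixed.

\begin{theorem}\label{T.barrier}
Let $B$ be any ball centered at the origin. Let $(U_s)_{0\leq s\leq1}$ be a continuous path in $1+H^1_0(B)$ with endpoints in $1+C^\infty_c(B)$, and assume that $E_\ep(U_s)<\La$ for all $s$. Given $\de>0$ and $k\geq1$, there are a global solution $u$, a time $T>0$, a Lipschitz curve $\xi(t)$ and a continuous path $W:[0,T]\to1+H^1(\RR^3)$ from $U_0$ to $U_1$ with the following properties.
\begin{enumerate}
\item The function $v(x,t):=u(x+\xi(t),t)$ satisfies
\[
\|v(0)-U_0\|_{C^k(B)}+\|v(T)-U_1\|_{C^k(B)}+\sup_{0\leq t\leq T}\|v(t)-W(t)\|_{H^1(B)}<\de\,.
\]
\item $E_\ep(W(t))<\La$ and $\|W(t)-1\|_{L^2(\RR^3\setminus B)}<\de$ for all $t$.
\item $P(W(t))$ is within distance $\de$ of $\{P(U_s):0\leq s\leq1\}$ for all $t$.
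\end{enumerate}
If every $U_s$ is even in $x_1$, so is $W(t)$. If (3) is dropped, one can take $\xi=0$.
\end{theorem}

The dilations $U(x/s)$, $0<s\leq1$, join any $U\in1+C^\infty_c(B)$ to the constant $1$ without increasing the energy. We therefore obtain:

\begin{corollary}
For any $U_0,U_1\in1+C^\infty_c(B)$, conclusions (1) and (2) hold with $\xi=0$ and any $\La>\max\{E_\ep(U_0),E_\ep(U_1)\}$.
\end{corollary}

In particular, a thin vortex link of any type can turn into one of any other type inside a fixed ball, at essentially no cost in energy there. In this generality the vortices might disappear and be created anew. In Theorem~\ref{T.rings} this is prevented by the momentum and the isoperimetric inequality, a combination that Jerrard \cite{Jerrard} used for a single ring.

The proof of Theorem~\ref{T.barrier} borrows from control theory. Combining damping with local controllability is the strategy of Dehman, G\'erard and Lebeau \cite{DGL} and Laurent \cite{Laurent} for Schr\"odinger equations. Passing from one equilibrium to another is an idea of Joly and Laurent \cite{JL} for waves; see also \cite{CKX}. What we add is the bound on energy and momentum along the whole trajectory. It comes from a moving container and an induction on the energy level. We must then remove the container and the control, and this calls for an approximation theorem.

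\subsection{Global approximation theorems for the nonlinear equation}

The main tool in \cite{EP} is a Runge theorem for the linear Schr\"odinger equation: a solution on a bounded spacetime domain can be approximated by global solutions if the complement of each time slice is connected. Its proof is by duality, and it applies to \eqref{GP} only when the nonlinearity is negligible.

We prove a version with no smallness assumption. Call a compact set $K\subset\RR^3\times\RR$ \emph{transparent} if each point $(x,t)\notin K$ is the intersection of two perpendicular lines in $\RR^3\times\{t\}$ that do not meet $K$. For instance, $K$ is transparent if its time slices are convex.

\begin{theorem}\label{T.Runge}
Fix $\ep>0$ and let $v$ be a smooth solution of \eqref{GP} in a neighborhood of a transparent compact set $K$. For any $k\geq1$ and $\de>0$ there is a global solution $u$ with $\|u-v\|_{C^k(K)}<\de$.
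\end{theorem}

The geometric hypothesis cannot be replaced by the topological one of the linear theory:

\begin{theorem}\label{T.cup}
Let $\ep=1$ and $K:=\{1\leq|x|\leq2,\ x_3\leq0\}\times[-2,2]$. Although the slices of $K$ have connected complement, there is a smooth solution of \eqref{GP} near $K$ that is not a limit in $C^1(K)$ of global solutions.
\end{theorem}

To prove Theorem~\ref{T.Runge} we cut off $v$, which produces a force supported away from $K$. We then let the nonlinearity generate this force, through the interaction of three high-frequency beams that come from far away and avoid $K$. Resonant rectangles of frequencies are familiar from \cite{CKSTT} and from geometric optics \cite{CDS}, and they were used to create forces in \cite{Sarychev}. Unwanted interactions are suppressed by concentrating the beams in time, a device known from convex integration \cite{CL}.

\subsection{Organization of the paper}

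Section~\ref{S.beams} contains the construction of the beams, and Section~\ref{S.Runge} the proofs of Theorems~\ref{T.Runge} and~\ref{T.cup}. Theorem~\ref{T.barrier} is proved in Section~\ref{S.barrier} and Theorem~\ref{T.rings} in Section~\ref{S.rings}. Section~\ref{S.obs} compares the result with observations, and the Appendix proves a unique continuation lemma. In Sections~\ref{S.beams}--\ref{S.barrier} we rescale so that $\ep=1$.

\section{A lemma on the replacement of a force by three beams}\label{S.beams}

Multiplication by $e^{-it}$ transforms \eqref{GP} into $\cR(u)=0$, where
\[
\cR(u):=i\pd_tu+\De u-|u|^2u\,.
\]
We work on $I:=[0,T]$ and set $\cS_I:=C^\infty(I,\cS(\RR^3))$. We use two standard facts \cite{Tao}. First, an $H^2$ solution of $\cR(u)=F\in\cS_I$ with Schwartz datum belongs to $\cS_I$. Second, the defocusing cubic equation on $\RR^2$ is globally well posed in $\cS(\RR^2)$, with smooth dependence on the datum.

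For functions that solve $\cR(u)=0$ near $K$, time derivatives are polynomials in space derivatives. Hence uniform convergence on $K$ of the space derivatives of order at most $2k$ implies convergence in $C^k(K)$.

\begin{lemma}\label{L.stab}
For $m\geq2$ and $\la\geq1$, set $\|r\|_{m,\la}:=\sum_{|\beta|\leq m}\la^{-|\beta|}\|\pd_x^\beta r\|_{L^2}$. Let $U$ be smooth, with $|\pd_x^\beta U|\leq A\la^{|\beta|}$ for $|\beta|\leq m$, and let $\rho:=\int_I\|\cR(U)-F\|_{m,\la}\,dt$. There is $C=C(A,m,T)$ such that, if $C\la^{3/2}\rho\leq1$, the solution of $\cR(u)=F$ with $u(0)=U(0)$ exists on $I$ and satisfies $\|u-U\|_{m,\la}\leq C\rho$.
\end{lemma}

\begin{proof}
Rescaling the Moser and Sobolev inequalities gives
\[
\big\||U+r|^2(U+r)-|U|^2U\big\|_{m,\la}\leq C(1+\|r\|_{L^\infty}^2)\|r\|_{m,\la}
\]
and $\|r\|_{L^\infty}\leq C\la^{3/2}\|r\|_{m,\la}$. Since $e^{it\De}$ preserves $\|\cdot\|_{m,\la}$, the claim follows from Gr\"onwall's inequality and a continuity argument for $r:=u-U$.
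\end{proof}

Fix nonzero orthogonal vectors $\ka_1,\ka_2$ and set $\ka_3:=\ka_1+\ka_2$. Let $\cT_j(r)$ be the closed tube of radius $r$ about the line $\RR\ka_j$, and let $I_0\subset(0,T)$ be a compact interval.

\begin{lemma}\label{L.beams}
There is a constant $C_0=C_0(k,\ka_1,\ka_2)\geq1$ with the following property. For $j=1,2,3$, let $\al_j(x,t)$ be smooth, constant in the direction $\ka_j$ and supported in $\cT_j(r)\times I_0$. Let $K\subset\RR^3\times I$ be a compact set disjoint from the sets $\cT_j(C_0r)\times I_0$, and let $F\in\cS_I$ vanish near $K$. If $v\in\cS_I$ solves
\begin{equation}\label{eqv}
\cR(v)=F+2\sum_{j=1}^3|\al_j|^2v+2\al_1\al_2\bar\al_3\,,
\end{equation}
then there are $u_\la\in\cS_I$ with $\cR(u_\la)=F$ and $u_\la\to v$ in $C^k(K)$ as $\la\to\infty$.
\end{lemma}

\begin{proof}
\step{Step 1: Classes of amplitudes}
Let $\phi_j:=\la\ka_j\cdot x-\la^2|\ka_j|^2t$, so that $\phi_3=\phi_1+\phi_2$. For $\nu=(n_1,n_2)\in\ZZ^2$ set $\phi_\nu:=n_1\phi_1+n_2\phi_2$ and $\ka_\nu:=n_1\ka_1+n_2\ka_2$. Then
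\begin{equation}\label{conj}
(i\pd_t+\De)(Ae^{i\phi_\nu})=e^{i\phi_\nu}\big(i\pd_t+\De+2i\la\ka_\nu\cdot\nabla-\la^2d_\nu\big)A\,,
\end{equation}
where $d_\nu:=n_1(n_1-1)|\ka_1|^2+n_2(n_2-1)|\ka_2|^2$. This number vanishes only for the \emph{resonant} indices $0$, $\nu_1:=(1,0)$, $\nu_2:=(0,1)$ and $\nu_3:=(1,1)$.

Write $x=(y_j,z_j)$, where $z_j:=x\cdot\ka_j/|\ka_j|$ and $y_j\in\ka_j^\perp$, and set $\tau_j:=t-z_j/(2\la|\ka_j|)$. An amplitude is a family of smooth functions on $\RR^3\times I$ indexed by $\la\geq1$. It belongs to $\cA$, $\cL$ or $\cB_j$ if, for every $N$, each of its spacetime derivatives is bounded uniformly in $\la$ by a multiple of
\[
\langle x\rangle^{-N}\,,\qquad\langle x\rangle^{-N}\langle\la\dist(t,I_0)\rangle^{-N}\,,\qquad\langle y_j\rangle^{-N}\langle\la\dist(\tau_j,I_0)\rangle^{-N}\,,
\]
respectively. Since $\la|t-\tau_j|\leq C|x|$, and $|x|\leq C(|y_j|+|y_l|)$ for $j\neq l$, we have
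\begin{equation}\label{prod}
\cL\subset\cA\cap\cB_j\,,\qquad\cA\cdot\cB_j\subset\cL\,,\qquad\cB_j\cdot\cB_l\subset\cL\quad(j\neq l)\,.
\end{equation}

We consider finite sums $U=\sum_\nu U_\nu e^{i\phi_\nu}$ with $U_0\in\cA$, $U_{\nu_j}\in\cB_j$ and all other $U_\nu\in\cL$. Using \eqref{conj}, we expand $\cR(U)-F=\sum_\nu\cR_\nu e^{i\phi_\nu}$. The product $U_\nu\bar U_{\nu'}U_{\nu''}$ contributes to the index $\nu-\nu'+\nu''$. By \eqref{prod} it lies in $\cL$, unless $\nu=\nu'=\nu''$ is resonant.

An amplitude is \emph{negligible} on an open set $Z\subset\RR^3$ if all its derivatives are $O(\la^{-N})$, for every $N$, on compact subsets of $Z\times I$. We say that $U$ is \emph{$r$-localized} if the following holds for each $\nu\neq0$. If $\nu\in\ZZ\nu_j$ for some $j$, then $U_\nu$ is negligible outside $\cT_j(r)$. Otherwise, $U_\nu$ is negligible outside the closed ball $\overline{B_r}$.

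Choose $C_1\geq1$ such that $\cT_j(r)\cap\cT_l(r)\subset\overline{B_{C_1r}}$ for $j\neq l$. If $U$ is $r$-localized, then $\cR(U)-F$ is $C_1r$-localized. Indeed, consider a triple product with nonzero total index. If the three indices lie in one line $\ZZ\nu_j$, so does the total index, and the product is negligible outside $\cT_j(r)$. If they do not, the product is negligible outside $\overline{B_{C_1r}}$.

\step{Step 2: The paraxial equation}
Fix $j$ and write $y,z,\tau$ for $y_j,z_j,\tau_j$. For $\nu=\nu_j$, the operator in \eqref{conj} is $\Pi_j+\pd_z^2$, where
\[
\Pi_j:=i\pd_t+2i\la|\ka_j|\pd_z+\De_y\,.
\]
In the coordinates $(t,y,\tau)$ one has $\Pi_j=i\pd_t+\De_y$, and the plane $z=0$ is $t=\tau$. Solving the planar cubic equation for each $\tau$, we define $A_j$ by
\[
\Pi_jA_j=|A_j|^2A_j\,,\qquad A_j|_{z=0}=\al_j\,,
\]
with $A_j:=0$ for $\tau\notin I_0$. As a function of $(t,y,\tau)$, $A_j$ is smooth, Schwartz in $y$ and independent of $\la$. Hence $A_j\in\cB_j$ and $\pd_zA_j\in\la^{-1}\cB_j$. Integrating in $z$, all derivatives of $A_j-\al_j$ are $O(\la^{-1}\langle z\rangle\langle y\rangle^{-N})$.

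Fix $\theta\in C^\infty_c(0,T)$ equal to $1$ near $I_0$. Given $f\in\la^{-p}\cL+\la^{-p-1}\cB_j$, let $V$ solve
\begin{equation}\label{parax}
\Pi_jV-2|A_j|^2V-A_j^2\bar V=\theta(\tau)f\,,\qquad V|_{z=0}=0\,,
\end{equation}
with $V:=0$ for $\tau\notin I$. We claim that
\begin{equation}\label{paraxb}
V\in\la^{-p-1}\cB_j\,,\qquad\pd_zV\in\la^{-p-1}\cL+\la^{-p-2}\cB_j\,.
\end{equation}
For fixed $\tau$, \eqref{parax} is a linear Schr\"odinger equation on $\RR^2$ with smooth bounded coefficients. Energy estimates in weighted Sobolev spaces bound each Schwartz seminorm of $V(t,\cdot,\tau)$ by the integral, between times $\tau$ and $t$, of a Schwartz seminorm of $f(\cdot,\cdot,\tau)$. Since $z=2\la|\ka_j|(t-\tau)$, the part of $f$ in $\la^{-p}\cL$ gains a factor $\la^{-1}$ in this integral. This gives the required bounds for the $y$-derivatives of $V$.

The time derivative at fixed $x$ commutes with $\Pi_j$ and is tangent to $z=0$. By induction, the same bounds therefore hold for all derivatives in $(t,y)$. The $z$-derivatives, and the second part of \eqref{paraxb}, then follow from
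\begin{equation}\label{dz}
\pd_zV=\frac1{2i\la|\ka_j|}\big(\theta f+2|A_j|^2V+A_j^2\bar V-i\pd_tV-\De_yV\big)\,.
\end{equation}

If $f$ is negligible outside a tube $\cT_j(r')$, so is $V$. Indeed, suppose that all derivatives of $V$ are locally $O(\la^{-N})$ outside the tube. Integrating \eqref{dz} from $z=0$ shows that they are locally $O(\la^{-N-1})$ there. For the same reason, $A_j$ is negligible outside $\cT_j(r)$.

\step{Step 3: Approximate solutions of any order}
We show that for each $p\geq0$ there is a $C_1^pr$-localized sum $U$ such that
\begin{gather}
U_0-v\in\la^{-1}\cA\,,\qquad U_{\nu_j}-A_j\in\la^{-1}\cB_j\,,\qquad U_\nu\in\la^{-1}\cL\,,\label{ind1}\\
\cR_0\in\la^{-p-1}\cA\,,\qquad\cR_{\nu_j}\in\la^{-p}\cL+\la^{-p-1}\cB_j\,,\qquad\cR_\nu\in\la^{-p}\cL\,,\label{ind2}
\end{gather}
where $\nu$ runs over the nonresonant indices. For $p=0$ take $U:=v+\sum_jA_je^{i\phi_j}$. By \eqref{eqv},
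\[
\cR_0=2\sum_j(|\al_j|^2-|A_j|^2)v+2(\al_1\al_2\bar\al_3-A_1A_2\bar A_3)\in\la^{-1}\cA\,.
\]
The remaining conditions follow from Steps 1 and 2.

To pass from $p$ to $p+1$, we first correct the nonzero indices. For nonresonant $\nu$, add $\cR_\nu/(\la^2d_\nu)$ to $U_\nu$. To $U_{\nu_j}$, add the solution $V$ of \eqref{parax} with $f:=-\cR_{\nu_j}$. The corrections are $C_1^{p+1}r$-localized and of size $\la^{-p-1}$ in their classes. They cancel the old residuals with $\nu\neq0$ and leave the following terms.
\begin{itemize}
\item The remaining linear terms in \eqref{conj} for nonresonant $\nu$. These lie in $\la^{-p-1}\cL$.
\item The terms $\pd_z^2V$, bounded by \eqref{paraxb}.
\item The terms $(1-\theta(\tau_j))\cR_{\nu_j}$, which lie in $\la^{-N}\cB_j$ for every $N$.
\item The change in $|U_{\nu_j}|^2U_{\nu_j}$ minus $2|A_j|^2V+A_j^2\bar V$. This lies in $\la^{-p-2}\cB_j$ by \eqref{ind1}.
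\item The changes in all other triple products. These lie in $\la^{-p-1}\cL$.
\end{itemize}
So \eqref{ind2} now holds with $p+1$ for the nonzero indices, while still $\cR_0\in\la^{-p-1}\cA$.

Next we add to $U_0$ the solution $V_0\in\la^{-p-1}\cA$ of
\[
(i\pd_t+\De)V_0-2\Big(|v|^2+\sum_j|\al_j|^2\Big)V_0-v^2\bar V_0=-\cR_0\,,\qquad V_0(0)=0\,.
\]
The terms of index $0$ in the nonlinearity that are linear in $V_0$ are $2V_0\sum_\nu|U_\nu|^2+\bar V_0\sum_\nu U_\nu U_{-\nu}$. By \eqref{ind1} and the bound on $A_j-\al_j$, they agree with the potential terms above modulo $\la^{-p-2}\cA$. Hence the new $\cR_0$ lies in $\la^{-p-2}\cA$. The other residuals change by elements of $\la^{-p-1}\cL$. This completes the induction.

\step{Step 4: The exact solution}
Take $m:=2k+2$, $p:=m+1$ and $C_0:=C_1^p$. Elements of $\cB_j$ have Sobolev norms $O(\la^{1/2})$, so $\|\cR(U)-F\|_{m,\la}=O(\la^{-p})$. Since $U(0)$ is a Schwartz function, Lemma~\ref{L.stab} gives $u_\la\in\cS_I$ with $\cR(u_\la)=F$ and $\|u_\la-U\|_{H^m}=O(\la^{-1})$.

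At each point of $K$, either $t\notin I_0$ or $x$ lies outside the three tubes $\cT_j(C_0r)$. Therefore all derivatives of the amplitudes $U_\nu$ with $\nu\neq0$ are $O(\la^{-N})$ on $K$, for every $N$. As $U_0-v\in\la^{-1}\cA$, the space derivatives of $u_\la-v$ of order at most $2k$ tend to zero uniformly on $K$.
\end{proof}

\section{Global approximation theorems for the Gross--Pitaevskii equation}\label{S.Runge}

\begin{proof}[Proof of Theorem~\ref{T.Runge}]
We may assume that $K\subset\RR^3\times(0,T)$. Set $m:=2k+2$.

\step{Step 1: Reduction to elementary forces}
Let $\chi$ be a cutoff function equal to $1$ near $K$ and supported in a small neighborhood of it. Put $v_0:=\chi e^{-it}v$. Then $f:=\cR(v_0)$ is smooth and compactly supported in $(\RR^3\times(0,T))\setminus K$.

Take a point $(x_0,t_0)\in\supp f$. Choose orthogonal vectors $\ka_1,\ka_2$ along two lines through this point that miss $K$. If $\ka_2$ is short enough, the line with direction $\ka_3=\ka_1+\ka_2$ also misses $K$. Center the tubes at $x_0$. For a small $r$ and a small interval $I_0$ around $t_0$, the sets $\cT_j(C_0r)\times I_0$ are then disjoint from $K$.

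We call a force \emph{elementary} if, for such a choice, it has the form $\theta(t)h(x)$ with $h=2h_1h_2$, where:
\begin{itemize}
\item $\theta$ is smooth and supported in the interior of $I_0$;
\item $h_j$ is smooth, constant along $\ka_j$ and supported in $\cT_j(r)$;
\item $h$ is supported in $B_{r/2}(x_0)$.
\end{itemize}
Consider a small cube centered at $x_0$ with edges parallel to $\ka_1$, $\ka_2$ and $\ka_1\times\ka_2$. A product of four functions of one variable that is compactly supported in this cube times the interior of $I_0$ is elementary. By a partition of unity and Fourier series, $f$ is therefore a limit in $C^\infty_c$ of finite sums of elementary forces.

By Lemma~\ref{L.stab} with $\la=1$, there is $v_1\in\cS_I$, as close to $v_0$ in $C^k(K)$ as we wish, such that $\cR(v_1)$ is a finite sum of elementary forces.

\step{Step 2: Removal of an elementary force}
Suppose that $v_1\in\cS_I$ solves $\cR(v_1)=F+\theta h$, where $\theta h$ is elementary and $F\in\cS_I$ vanishes near $K$. We show that $v_1$ is a limit in $C^k(K)$ of solutions of $\cR(u)=F$ in $\cS_I$.

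Let $\gamma_n(t)\geq0$ be smooth and $1/n$-periodic, such that $\gamma_n^3$ has mean $1$ and $\gamma_n^2$ has mean at most $1/n$. A train of tall narrow spikes will do. Let $\tilde\theta\in C^\infty_c(I_0)$ equal $1$ on $\supp\theta$. Let $h_3$ be constant along $\ka_3$, supported in $\cT_3(r)$ and equal to $1$ on $\cT_3(r/2)$. Set
\[
\al_1:=\gamma_n\theta h_1\,,\qquad\al_2:=\gamma_n\tilde\theta h_2\,,\qquad\al_3:=\gamma_n\tilde\theta h_3\,.
\]
Then $2\al_1\al_2\bar\al_3=\gamma_n^3\theta h$, while $|\al_j|^2\to0$ in $L^1(I,W^{m,\infty})$ as $n\to\infty$.

Let $v^n$ solve \eqref{eqv} with $v^n(0)=v_1(0)$. The functions $\rho_n(t):=\int_0^t(\gamma_n^3-1)\theta$ tend to zero uniformly, and $r_n:=v^n-v_1+i\rho_nh$ satisfies
\[
(i\pd_t+\De)r_n=|v^n|^2v^n-|v_1|^2v_1+2\sum_j|\al_j|^2v^n+i\rho_n\De h\,,\qquad r_n(0)=0\,.
\]
By Gr\"onwall's inequality, $v^n$ exists on $I$ for large $n$ and $v^n\to v_1$ in $C(I,H^m)$. In particular $v^n\to v_1$ in $C^k(K)$. Applying Lemma~\ref{L.beams} to $v^n$, for a fixed large $n$, proves the claim.

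Removing the elementary forces one at a time, we obtain $v_2\in\cS_I$ with $\cR(v_2)=0$ and $\|v_2-e^{-it}v\|_{C^k(K)}$ as small as we wish.

\step{Step 3: The condition at infinity}
Let $\beta$ be a smooth real function that vanishes on $B_1$ and equals $1$ outside $B_2$. The function $G_L:=\beta(x/L)e^{-it\beta(x/L)^2}$ solves $i\pd_tG_L=|G_L|^2G_L$, and $\|\De G_L\|_{H^m}=O(L^{-1/2})$. Since $v_2\in\cS_I$, it follows that $\cR(v_2+G_L)\to0$ in $L^1(I,H^m)$ as $L\to\infty$.

By Lemma~\ref{L.stab}, the solution $\tilde u$ of $\cR(\tilde u)=0$ with datum $v_2(0)+\beta(x/L)$ is close to $v_2+G_L$ in $C(I,H^m)$. For large $L$, $G_L$ vanishes near $K$. The datum lies in $1+\cS$, so $e^{it}\tilde u$ extends to a global solution, and this solution approximates $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.cup}]
Every smooth solution of \eqref{GP} satisfies
\[
\pd_t\Imag(\bar u\,\pd_3u)=\tfrac12\pd_3\De|u|^2-2\operatorname{div}\Real(\pd_3\bar u\,\nabla u)-\tfrac12\pd_3|u|^4\,.
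\]
Let $\psi:=\max\{-x_3-t^2,0\}$ and $Y:=-\zeta(x)\psi^5$, where $\zeta\in C^\infty_c(B_2)$ equals $1$ on $B_1$. Testing the identity with $Y$ shows that $\int_{\RR^4}D(u)=0$ for global solutions, where
\[
D(u):=\pd_tY\Imag(\bar u\,\pd_3u)+2\nabla Y\cdot\Real(\pd_3\bar u\,\nabla u)+\tfrac12|u|^4\pd_3Y-\tfrac12|u|^2\De\pd_3Y\,.
\]
The support of $Y$ is contained in $K\cup(B_1\times[-1,1])$. For $x\in B_1$,
\begin{align*}
D(u)&=10\psi^4\big(t\Imag(\bar u\,\pd_3u)+|\pd_3u|^2\big)+\tfrac52\psi^4|u|^4-30\psi^2|u|^2\\
&\geq\tfrac52\psi^4|u|^4-33\psi^2|u|^2\geq-C\,.
\end{align*}
Hence $\int_KD(u)$ is bounded above by an absolute constant for all global solutions, and also for their limits in $C^1(K)$. It suffices to find local solutions for which this integral is arbitrarily large.

Take unit vectors $x_0,\omega$ with negative third components and $x_0\cdot\omega<0$. The line $x_0+s\omega$ enters $B_1$ at $s=0$. Choose $\theta\in C^\infty_c(\RR)$ equal to $1$ on $[-3,s_0]$ and supported in $(-4,2s_0)$, where $s_0>0$ is so small that $x_0+s\omega\in B_1$ for $0<s\leq2s_0$. Let $w$ solve $\cR(w)=0$ with a nonzero datum $\al\in C^\infty_c(B_r)$, where $r$ is small. Set
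\[
U:=\theta(2\la t)\,w(x-x_0-2\la t\omega,t)\,e^{i(\la\omega\cdot x-\la^2t)}\,.
\]

By Galilean invariance, $\cR(U)$ vanishes except at the times $|t|\leq C/\la$ at which $\theta(2\la t)$ is not locally constant. At these times the ball $B_r(x_0+2\la t\omega)$ avoids a fixed neighborhood of the shell $1\leq|x|\leq2$. Moreover, $w$ vanishes to infinite order at $t=0$ outside $B_r$. So, if $\chi$ is a cutoff equal to $1$ near the shell and supported in that neighborhood, $\chi\cR(U)$ is $O(\la^{-N})$ in all Sobolev norms for every $N$.

Lemma~\ref{L.stab}, applied on $[-3,3]$, gives a solution $v_\la$ of $\cR(v_\la)=(1-\chi)\cR(U)$ with $\|v_\la-U\|_{C^1(K)}=O(\la^{-N})$. Then $e^{it}v_\la$ solves \eqref{GP} near $K$. Only the second term of $D$ contributes at leading order. Changing variables to $s=2\la t$ and integrating in $s$, we find
\[
\int_KD(e^{it}v_\la)=\la\,\omega_3\int|\al(y)|^2\,Y(x(y),0)\,dy+O(1)\,,
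\]
where $x(y)$ is the point at which the line $x_0+y+\RR\omega$ enters $B_1$. Both $\omega_3$ and $Y(x(y),0)$ are negative, so the right side tends to $+\infty$.
\end{proof}

\section{Energy barriers}\label{S.barrier}

In this section we prove Theorem~\ref{T.barrier}. We write $E:=E_1$ and $B=B_R$, and use the real inner product $\langle f,g\rangle:=\Real\int\bar fg$. If the path $U_s$ is even in $x_1$, all function spaces are understood to consist of even functions.

\subsection{A moving container}

Let $\Phi:\RR^3\to[0,\La]$ be a smooth function that vanishes on the set $\{P(U_s)\}$ and equals $\La$ at distance at least $\de$ from it. In the even case this set lies in the plane $P_1=0$, and we take $\Phi$ even in $P_1$. If condition (3) of the theorem is not required, take $\Phi:=0$.

Let $b:\RR^3\to[0,1]$ be a smooth radial function that vanishes exactly on $\overline{B_{R+\eta}}$ and equals $1$ outside $B_{R+2\eta}$. For $w\in H^1(\RR^3)$ define
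\[
\cH(w):=E(1+w)+\frac M2\int b|w|^2\,dx+\Phi(P(1+w))\,,
\]
where $M\geq2+\sup|\nabla\Phi|^2$. By Sobolev's inequality, $\|w\|_{H^1}^2\leq C\cH(w)$. Furthermore, if $\cH(w)<\La$, then
\[
\|w\|_{L^2(\RR^3\setminus B)}^2\leq2\La/M+C\La\,|B_{R+2\eta}\setminus B|^{2/3}\,.
\]
We fix $\eta$ small and $M$ large, so that $\cH(w)<\La$ implies that $W:=1+w$ satisfies conditions (2) and (3). Note that $\cH(U_s-1)=E(U_s)<\La$.

The derivative of $\cH$ is $\cH'(w)=-\De w+N(w)+iq(w)\cdot\nabla w$, where
\[
N(w):=(|1+w|^2-1)(1+w)+Mbw\,,\qquad q(w):=-\nabla\Phi(P(1+w))\,.
\]
We consider the control system
\begin{equation}\label{control}
i\pd_tw=-\De w+N(w)+iq(t)\cdot\nabla w+bg\,,\qquad q\in L^\infty_t\,,\quad g\in L^2_tH^1\,.
\end{equation}
If $\dot\xi=q$, then $z(x,t):=w(x-\xi(t),t)$ solves the same equation without the first order term and with $b$ and $g$ translated. In particular, $1+z$ solves \eqref{GP} in the moving ball $|x-\xi(t)|<R+\eta$. When $\Phi=0$ we shall only use $q=0$.

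On bounded time intervals, solutions of $(i\pd_t+\De)z=f$ satisfy
\begin{align}
\|z\|_{L^\infty H^1}+\|z\|_{L^4L^\infty}&\leq C(\|z(0)\|_{H^1}+\|f\|_{L^1H^1})\,,\label{Str}\\
\|\chi z\|_{L^2H^{s+1/2}}&\leq C(\|z(0)\|_{H^s}+\|f\|_{L^1H^s})\,,\qquad\chi\in C^\infty_c(\RR^3)\,.\label{smooth}
\end{align}
The first bound follows from the endpoint Strichartz estimate \cite{Tao} and the inequality $\|z\|_{L^\infty}^2\leq C\|z\|_{L^6}\|\nabla z\|_{L^6}$. The second is the local smoothing estimate \cite{CS}.

For $s\geq1$ one has $\|N(w)\|_{H^s}\leq C(1+\|w\|_{L^\infty}^2)\|w\|_{H^s}$. Thus the usual contraction argument for $z$ shows that \eqref{control} is locally well posed in $C_tH^1\cap L^4_tL^\infty$. The existence time is controlled by the $H^1$ norm, and higher regularity persists. The argument also applies when $q$ and $g$ are given by the feedback law \eqref{feedback} below, which is locally Lipschitz in $(z,\xi)\in H^1\times\RR^3$.

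We write $w_0\leadsto w_1$ if some solution of \eqref{control} goes from $w_0$ to $w_1$ with $\cH<\La$ at all times. If also $w_1\leadsto w_0$, we say that the two points are \emph{equivalent}.

\subsection{Critical points}

\begin{lemma}\label{L.PS}
If $\cH(w_n)$ is bounded and $\cH'(w_n)\to0$ in $H^{-1}$, then a subsequence of $w_n$ converges in $H^1$.
\end{lemma}

\begin{proof}
Along a subsequence, $q(w_n)\to q$ and $(1-b)w_n$ converges in $L^2$. Then $A(w_n)$ converges in $H^{-1}$, where $A(w):=-\De w+N(w)+M(1-b)w+iq\cdot\nabla w$. The map $u\mapsto|u|^2u$ is monotone and $M\geq2+|q|^2$, so
\[
\langle A(w)-A(w'),w-w'\rangle\geq\tfrac12\|w-w'\|_{H^1}^2\,.
\]
Hence the subsequence is Cauchy.
\end{proof}

\begin{lemma}\label{L.local}
Each critical point $e$ of $\cH$ with $\cH(e)<\La$ has a neighborhood in $H^1$ whose points are all equivalent.
\end{lemma}

\begin{proof}
By elliptic regularity, $e\in H^m$ for all $m$. It is a stationary solution of \eqref{control} with $g=0$ and the constant velocity $q:=q(e)$, which we keep fixed. The map $(w(0),g)\mapsto w(1)$ is smooth near $(e,0)$. By the implicit function theorem, it suffices to show that its derivative with respect to $g$ is onto $H^1$. The resulting trajectories stay close to $e$, and hence in $\{\cH<\La\}$.

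The linearized equation is $i\pd_tr=Lr+bg$, where $L:=-\De+iq\cdot\nabla+N'(e)$ is symmetric for $\langle\cdot,\cdot\rangle$. It defines a real-linear group $S(t)$ on each $H^s$ that preserves the form $\langle i\,\cdot,\cdot\rangle$. The derivative in question is
\[
\mathcal Fg:=\int_0^1S(1-t)\big(-ibg(t)\big)\,dt\,.
\]
For $h\in H^1$ and $g(t):=iS(t-1)h$ we obtain $\mathcal Fg=h-\cK h$, where
\[
\cK h:=\int_0^1S(1-t)(1-b)S(t-1)h\,dt\,.
\]
Since $1-b$ has compact support, \eqref{smooth} and the Aubin--Lions lemma show that $\cK$ is compact on $H^1$. So the range of $\mathcal F$ contains a closed subspace of finite codimension, and is therefore closed.

Suppose that $\varphi_1\in H^{-1}$ satisfies $\langle i\varphi_1,\mathcal Fg\rangle=0$ for all $g$. Then $\varphi(t):=S(t-1)\varphi_1$ satisfies $b\varphi=0$ for $0<t<1$. A mollification of $\varphi$ in time still solves $i\pd_t\varphi=L\varphi$, and by elliptic regularity it is continuous with values in $H^1$. It is supported in $\overline{B_{R+\eta}}$. After the change of variables $x\mapsto x-qt$, Lemma~\ref{L.UC} shows that it vanishes. Hence $\varphi_1=0$, and $\mathcal F$ is onto.
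\end{proof}

\begin{lemma}\label{L.descent}
If $\cH(w_*)<\mu\leq\La$, there are critical points $e_\pm$ with $e_-\leadsto w_*\leadsto e_+$. Both are joined to $w_*$ by paths in $\{\cH<\mu\}$.
\end{lemma}

\begin{proof}
Solve \eqref{control} from $w(0)=w_*$ with the feedback
\begin{equation}\label{feedback}
q:=q(w)\,,\qquad g:=-i(1-\De)^{-1}\big(b\cH'(w)\big)\,.
\end{equation}
The equation becomes $\pd_tw=-i\cH'(w)-b(1-\De)^{-1}b\cH'(w)$. Direct computation, justified by approximation with smooth data, gives
\[
\frac d{dt}\cH(w)=-\|b\cH'(w)\|_{H^{-1}}^2\,,\qquad\frac d{dt}P(1+w)=\langle\nabla w,Mbw+bg\rangle\,.
\]
Hence $w$ exists for all $t\geq0$ and is bounded in $H^1$, and $q(w(t))$ is uniformly Lipschitz.

Set $w_n(t):=w(n+t)$ for $0\leq t\leq1$. Then $b\cH'(w_n)\to0$ in $L^2H^{-1}$. By \eqref{Str} and \eqref{smooth}, $w_n$ is bounded in $L^4L^\infty\cap L^2H^{3/2}_{\rm loc}$, and $\pd_tw_n$ is bounded in $L^\infty H^{-1}$. Along a subsequence, $w_n\to\omega$ in $L^2H^1_{\rm loc}\cap C_tL^2_{\rm loc}$ and $q(w_n)\to q_\infty$ uniformly. The limit $\omega\in L^\infty H^1\cap L^4L^\infty$ satisfies
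\begin{equation}\label{limit}
i\pd_t\omega=-\De\omega+N(\omega)+iq_\infty(t)\cdot\nabla\omega\,,\qquad b\,\pd_t\omega=0\,.
\end{equation}
So $\omega$ is independent of time in $O:=\{|x|>R+\eta\}$. We claim that it is independent of time everywhere.

If $q_\infty$ is constant, the difference $\omega(t+h)-\omega(t)$ is supported in $\overline{B_{R+\eta}}$. After translation by $q_\infty t$ it satisfies the hypotheses of Lemma~\ref{L.UC}, because $\|\omega(t)\|_{L^\infty}^2\in L^2_t$. Hence it vanishes.

If $q_\infty$ is not constant, \eqref{limit} shows that $a\cdot\nabla\omega=0$ in $O$ for some vector $a\neq0$. Each point of $O$ is joined to infinity, within $O$, by a ray parallel to $\pm a$. Since $\omega(t)\in L^2$, we get $\omega=0$ in $O$. Lemma~\ref{L.UC}, applied to $\omega(x-\int_0^tq_\infty,t)$, then gives $\omega=0$. This proves the claim.

The right side of the first equation in \eqref{limit} thus vanishes. Passing to a further subsequence, we find a time $t$ such that $\cH'(w_n(t))\to0$ in $H^{-1}_{\rm loc}$ and $b\cH'(w_n(t))\to0$ in $H^{-1}$. Hence $\cH'(w_n(t))\to0$ in $H^{-1}$. By Lemma~\ref{L.PS}, $w_n(t)$ accumulates at a critical point $e_+$, and Lemma~\ref{L.local} gives $w_*\leadsto e_+$. The trajectory, followed by a short segment, is a path from $w_*$ to $e_+$ in $\{\cH<\mu\}$.

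To obtain $e_-$, change the sign of $g$ in \eqref{feedback} and solve backward in time.
\end{proof}

\subsection{Induction on the energy level}

The points $e_+$ and $e_-$ may differ, and time reversal does not relate them, because it reverses the orientation of the vortices. The next argument shows that they are nevertheless equivalent.

\begin{proposition}\label{P.connect}
Any two points joined by a path in $\{\cH<\La\}$ are equivalent.
\end{proposition}

\begin{proof}
Let $\mu$ be the supremum of the levels $\mu'\in[0,\La]$ such that any two points joined by a path in $\{\cH<\mu'\}$ are equivalent. Since paths are compact, $\mu$ itself has this property. Suppose that $\mu<\La$.

The set $Z$ of critical points at level $\mu$ is compact by Lemma~\ref{L.PS}; it may be empty. Let $\cN$ be the union of $\{\cH<\mu\}$ and of open neighborhoods of the points of $Z$ given by Lemma~\ref{L.local}. The equivalence class is locally constant on the open set $\cN$. So any two points joined by a path in $\cN$ are equivalent.

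Choose $\rho>0$ such that $\cN$ contains the $2\rho$-neighborhood of $Z$. By Lemma~\ref{L.PS}, there are $c>0$ and $0<\ka<\min\{c\rho,\La-\mu\}$ such that
\[
\|\cH'(w)\|_{H^{-1}}\geq c\qquad\text{if }\mu\leq\cH(w)\leq\mu+\ka\text{ and }\dist(w,Z)\geq\rho\,.
\]
The $H^1$ gradient flow of $\cH$ is defined for all positive times, and at time $2\ka/c^2$ it maps $\{\cH<\mu+\ka\}$ into $\cN$. Indeed, an orbit that stays in $\{\cH\geq\mu\}$ until then must visit the $\rho$-neighborhood of $Z$. It cannot afterwards leave the $2\rho$-neighborhood, since this would lower $\cH$ by at least $c\rho>\ka$.

The gradient flow fixes critical points. Hence two critical points joined by a path in $\{\cH<\mu+\ka\}$ are also joined by a path in $\cN$, and are equivalent.

Now let $w,w'$ be any points joined by a path in $\{\cH<\mu+\ka\}$. Lemma~\ref{L.descent} gives critical points in the same path component with $w\leadsto e_+$ and $e_-'\leadsto w'$. Since $e_+\leadsto e'_-$, we obtain $w\leadsto w'$, and likewise $w'\leadsto w$. This contradicts the definition of $\mu$.
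\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.barrier}]
Let $w^\flat$ be the solution of \eqref{control} with $q=0$ and $g=0$ that ends at $U_1-1$. We take it on a time interval of length $\tau$ so short that $\cH(w^\flat)<\La$. It is smooth. By Proposition~\ref{P.connect} we can steer $U_0-1$ to the starting point of $w^\flat$, and then follow $w^\flat$. This gives a trajectory $w$ on some interval $[0,T]$, with velocity $q=\dot\xi$. The path $W:=1+w$ satisfies (2) and (3).

We next replace $w$ by a smooth trajectory. On $[0,T-\tau]$, keep $q$ and approximate $g$ in $L^2H^1$ by smooth compactly supported functions. This gives a solution $\tilde w$ with $\tilde w(0)=U_0-1$ that is continuous with values in every $H^m$ and is as close to $w$ in $C_tH^1$ as we wish.

On $[T-\tau,T]$ we use local smoothing to upgrade this closeness. Let $\tilde w$ evolve with $q=0$ and $g=0$, and set $r:=\tilde w-w^\flat$. Then
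\[
\|N(w^\flat+r)-N(w^\flat)\|_{H^s}\leq C_s(1+\|r\|_{L^\infty}^2)\|r\|_{H^s}\,.
\]
Suppose that $r(t_0)$ is small in $H^s$ for some $s\geq1$. Then $r$ remains small in $H^s$. By \eqref{smooth}, any given later subinterval contains a time $t_1$ with
\[
\|(1-b)r(t_1)\|_{H^{s+1/2}}\leq C\|r(t_0)\|_{H^s}\,,
\]
where $C$ depends on $s$ and on the length of the subinterval. At time $t_1$ we restart $\tilde w$ from $w^\flat(t_1)+(1-b)r(t_1)$. This does not change $\tilde w$ in $B_{R+\eta}$. After $2k+2$ such steps, in fixed disjoint subintervals, $r(T)$ is as small as we wish in $H^{k+2}$. Throughout, $r$ stays small in $H^1$.

Continue $\tilde w$ slightly beyond $[0,T]$ with $q=0$ and $g=0$. In the open set $|x-\xi(t)|<R+\eta$, the function $1+\tilde w(x-\xi(t),t)$ solves \eqref{GP} and has continuous space derivatives of all orders. It is therefore smooth there, and it satisfies (1) with an arbitrarily small error. The set
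\[
K:=\{(x,t):0\leq t\leq T,\ |x-\xi(t)|\leq R\}
\]
has convex slices, so Theorem~\ref{T.Runge} provides the global solution $u$.
\end{proof}

\section{Reconnection of thin vortex rings}\label{S.rings}

We now prove Theorem~\ref{T.rings}. Constants in this section are independent of $\ep$.

\subsubsection*{Step 1: A path from two rings to one}

For $0\leq s\leq1$ set $a:=2(1-s)$. Let $D_s\subset\RR^2$ be the union of the two disks with centers $(\pm a,0)$ and radius $\rho_s$, where $\rho_s\in[1,\sqrt2]$ is fixed by $|D_s|=2\pi$. Then $\pd D_0=\Ga_0$ and $\pd D_1=\Ga_1$.

The union of two disks with these centers and radius $r$ has perimeter and area
\[
\ell(a,r)=4r(\pi-\beta)\,,\qquad2r^2(\pi-\beta+\sin\beta\cos\beta)\,,
\]
where $\beta:=\arccos\min\{1,a/r\}$. For $r=\rho_s$ we get $\rho_s^2(\pi-\beta)\leq\pi$, and so $\ell(a,\rho_s)\leq4\pi$. Since $\ell$ is H\"older continuous with exponent $1/2$,
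\begin{equation}\label{perim}
\ell(a,\rho_s+h)\leq4\pi+C|h|^{1/2}\,,\qquad|h|\leq1/4\,.
\end{equation}

Let $Q(\zeta)=\varrho(|\zeta|)\zeta/|\zeta|$, $\zeta\in\mathbb C$, be the degree-one vortex. It is the smooth solution of $\De Q+(1-|Q|^2)Q=0$ with $\varrho'(0)>0$, $0<\varrho<1$ on $(0,\infty)$, $1-\varrho=O(r^{-2})$ and $\varrho'=O(r^{-3})$ \cite{HH}. Its energy density $e_Q$ is $O(\langle\zeta\rangle^{-2})$, and the integral of $e_Q$ over a disk of large radius $r$ is $\pi\log r+O(1)$.

Let $\sigma$ be smooth and nondecreasing, with $\sigma(h)=h$ for $|h|\leq1/4$ and $\sigma'(h)=0$ for $|h|\geq1/2$. Let $\chi\in C^\infty_c(B_5)$ be radial, with values in $[0,1]$ and equal to $1$ on $B_4$. Define
\[
h_s:=\big((|x_1|-a)^2+x_2^2\big)^{1/2}-\rho_s\,,\qquad\zeta_s:=\sigma(h_s)-ix_3\,,\qquad\vartheta_s:=\arg\zeta_s\in(-\pi,\pi]\,,
\]
and
\begin{equation}\label{defV}
V^\ep_s:=\varrho(|\zeta_s|/\ep)^{\chi}\,e^{i\chi\vartheta_s}\,.
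\end{equation}
In $B_4$ this is $Q(\zeta_s/\ep)$, while outside $B_4$ the number $\zeta_s$ stays away from $(-\infty,0]$. Thus $V_s^\ep$ is Lipschitz, even in $x_1$ and equal to $1$ outside $B_5$. It depends continuously on $s$ in $H^1$, by dominated convergence. For $s=0$ and $s=1$ it is smooth, because $\sigma(h_s)$ is constant near the singular points of $h_s$. In these two cases $0$ is a regular value, and the zero set is $\Ga_s$.

The energy outside the set $\{|h_s|<1/4\}\cap B_4$ is $O(1)$. Inside this set $|\nabla h_s|=1$, and the level curve $\{h_s=h\}$ has length $\ell(a,\rho_s+h)$. The coarea formula and \eqref{perim} give
\begin{align}
E_\ep(V^\ep_s)&\leq\int_{|h|<1/4,\ |x_3|<4}(4\pi+C|h|^{1/2})\,\ep^{-2}e_Q\Big(\frac{h-ix_3}\ep\Big)\,dh\,dx_3+C\notag\\
&\leq4\pi^2|\log\ep|+C\,.\label{upper}
\end{align}
For $s=0$ the same computation gives $E_\ep(V_0^\ep)=4\pi^2|\log\ep|+O(1)$.

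Let $X_s$ be the pointwise gradient of $\chi\vartheta_s$. Then $\Imag(\bar V^\ep_s\nabla V^\ep_s)=|V^\ep_s|^2X_s$. On $B_5$ we have $|X_s|\leq C/|\zeta_s|$ and $1-|V_s^\ep|^2\leq C\ep^2/(\ep^2+|\zeta_s|^2)$. By the coarea formula, $\Imag(\bar V^\ep_s\nabla V^\ep_s)=X_s+O(\ep)$ in $L^1$.

The compactly supported function $\chi\vartheta_s$ jumps by $-2\pi$ as one crosses $D_s\times\{0\}$ upward. Hence $X_s$ is a distributional gradient plus $2\pi e_3$ times the area measure on $D_s\times\{0\}$. With $\Omega:=B_{R+2}$ we conclude that, uniformly in $s$,
\begin{equation}\label{mom}
P(V^\ep_s)=2\pi^2e_3+O(\ep)\,,\qquad\|JV^\ep_s-\pi\,\pd D_s\|_{*,\Omega}=O(\ep)\,.
\end{equation}

\subsubsection*{Step 2: The solution and its vorticity}

Apply Theorem~\ref{T.barrier} to the path $V^\ep_s$, with $\La:=4\pi^2|\log\ep|+C$, with $k+1$ in place of $k$, and with $\de\leq\ep$ very small depending on $\ep$. We obtain $u_\ep$, $T_\ep$, $\xi_\ep$ and an even path $W_\ep(t)$.

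If $\de$ is small enough, property (1) of Theorem~\ref{T.rings} follows from the implicit function theorem. Property (2) follows from \eqref{upper} and the trace inequality
\[
\|w\|_{L^2(\pd B)}^2\leq C\|w\|_{L^2(\RR^3\setminus B)}\|w\|_{H^1(\RR^3\setminus B)}\,.
\]
We may also assume that the vorticities and the energy densities of $v_\ep(t)$ and $W_\ep(t)$ differ by less than $\ep$ in $L^1(B)$. So it suffices to prove (3) and (4) for $W_\ep$.

We use the following theorem of Jerrard and Soner \cite{JS} and Alberti, Baldo and Orlandi \cite{ABO}. \emph{If $E_\ep(U_\ep;\Omega)\leq C|\log\ep|$ along a sequence $\ep\to0$, then along a subsequence $\|JU_\ep-\pi\Ga\|_{*,\Omega}\to0$. Here $\Ga$ is an integer rectifiable $1$-current without boundary in $\Omega$, and its length measure $|\Ga|$ satisfies}
\begin{equation}\label{liminf}
\pi|\Ga|(O)\leq\liminf_{\ep\to0}\frac{E_\ep(U_\ep;O)}{|\log\ep|}\qquad\text{\emph{for all open }}O\subset\Omega\,.
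\end{equation}

Let $\cG$ be the set of cycles in $\overline B$ that have length at most $4\pi$ and area $2\pi$, and that are mapped to their negatives by the reflection $x_1\mapsto-x_1$. By the Federer--Fleming theorem, $\cG$ is compact for $\|\cdot\|_{*,\Omega}$. From now on distances refer to this norm. Set $\mu_\ep(t):=JW_\ep(t)/\pi$, which is continuous in $t$. We claim that
\begin{equation}\label{eta}
\eta_\ep:=\sup_{0\leq t\leq T_\ep}\dist(\mu_\ep(t),\cG)\to0\,.
\end{equation}

Take any sequence $\ep\to0$ and any sequence of times, and let $w_\ep:=W_\ep-1$ at those times. Along a subsequence, $\mu_\ep$ converges to a current $\Ga$. It has length at most $4\pi$ by \eqref{liminf}, and it has the required symmetry because $w_\ep$ is even. For $Y\in C^\infty_c(\Omega,\RR^3)$,
\[
\int Y\cdot JW_\ep=\frac12\int\curl Y\cdot\Imag(\bar w_\ep\nabla w_\ep)\,.
\]
The current $\Imag(\bar w_\ep\nabla w_\ep)$ has norm $O(\ep|\log\ep|^{1/2})$ in $L^1(\RR^3\setminus B)$. Therefore $\Ga$ is supported in $\overline B$. Taking $Y=\frac12e_3\times x$ near $\overline B$, we see that $\pi$ times the area of $\Ga$ equals $\lim P_3(W_\ep)$. This limit is $2\pi^2$ by \eqref{mom} and Theorem~\ref{T.barrier}(3). So $\Ga\in\cG$, which proves \eqref{eta}.

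\subsubsection*{Step 3: Geometry of the limiting cycles}

Let $\cC\subset\cG$ be the compact set of twin rings, and let $\cD$ be the closure of $\cG\setminus\cC$.

\begin{lemma}\label{L.iso}
Every cycle in $\cG\setminus\cC$ contains a loop of length at least $2\pi$ that meets the plane $x_1=0$. Every element of $\cC\cap\cD$ is a pair of tangent rings.
\end{lemma}

\begin{proof}
A cycle $\Ga\in\cG$ is a sum of simple closed curves $\gamma_i$ with $|\Ga|=\sum_i|\gamma_i|$ \cite[4.2.25]{Federer}. Let $\ell_1\geq\ell_2\geq\cdots$ be their lengths. By the isoperimetric inequality, $\gamma_i$ has area at most $\ell_i^2/4\pi$, with equality only for a horizontal counterclockwise circle. Hence
\[
2\pi\leq\frac1{4\pi}\sum_i\ell_i^2\leq\frac{\ell_1}{4\pi}\sum_i\ell_i\leq\ell_1\,.
\]
Suppose that $\gamma_1$ does not meet the plane. Then it lies in one of the open half-spaces, each of which carries length at most $2\pi$ by symmetry. So $\ell_1=2\pi$, and $\Ga$ consists of $\gamma_1$ and its mirror image. The area of $\gamma_1$ is then $\pi$, so $\gamma_1$ is a horizontal unit circle and $\Ga\in\cC$. This proves the first statement.

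Now let $\Ga_n\in\cG\setminus\cC$ converge to disjoint twin rings. These lie in $\{|x_1|>r\}$ for some $r\in(0,1)$. By lower semicontinuity, $\liminf|\Ga_n|(\{|x_1|>r\})\geq4\pi$. On the other hand, the first statement gives $|\Ga_n|(\{|x_1|\leq r\})\geq2r$. This contradicts the bound on the length.
\end{proof}

\subsubsection*{Step 4: The contact time}

Let $t_\ep$ be the first time at which $\dist(\mu_\ep(t),\cD)\leq\eta_\ep$. By \eqref{mom} and Lemma~\ref{L.iso},
\[
\mu_\ep(0)\to\Ga_0\notin\cD\,,\qquad\mu_\ep(T_\ep)\to\Ga_1\notin\cC\,.
\]
Since $\cG=\cC\cup\cD$, for small $\ep$ the time $t_\ep$ exists and is positive. Moreover $\dist(\mu_\ep(t),\cC)\leq\eta_\ep$ on $[0,t_\ep]$, and consequently $t_\ep<T_\ep$. At time $t_\ep$ the distances to both $\cC$ and $\cD$ are at most $\eta_\ep$. By compactness, $\dist(\mu_\ep(t_\ep),\cC\cap\cD)\to0$.

Let $\Ga_\ep(t)$ be a point closest to $\mu_\ep(t)$ in $\cC$ for $t<t_\ep$, in $\cC\cap\cD$ for $t=t_\ep$, and in $\cG$ for $t>t_\ep$. Property (3) follows from \eqref{eta} and Lemma~\ref{L.iso}, and the rings $\Ga_\ep(t_\ep)$ are tangent.

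The point of tangency $p$ lies on the plane $x_1=0$, and the rings contain the points $p\pm2e_1$. These points belong to $\overline B$, so $|p|^2+4\leq R^2$. This gives $\dist(p,\pd B)\geq2/R$.

Finally, take any sequence $\ep\to0$ and any times $t\leq t_\ep$. Along a subsequence, $\Ga_\ep(t)$ converges to twin rings $\Ga$, also in the Hausdorff distance. By \eqref{liminf}, the $r/2$-neighborhood of $\Ga$ carries energy at least $(4\pi^2-o(1))|\log\ep|$. The total energy of $W_\ep(t)$ is at most $4\pi^2|\log\ep|+C$. So the energy at distance at least $r$ from $\Ga_\ep(t)$ is $o(|\log\ep|)$. This proves (4), and with it Theorem~\ref{T.rings}.\qed

\section{Comparison with observations}\label{S.obs}

\subsubsection*{Change of parity and loss of length}
The number of vortices changes from two to one, as in the simulations of colliding rings in \cite{KL}. The area, which measures the momentum, is preserved, while the length drops from $4\pi$ to $2\sqrt2\pi$. A fraction $1-1/\sqrt2$ of the initial energy thus leaves the ball. The solution $\bar u_\ep(x,-t)$ shows the opposite process, in which one thin ring absorbs energy and splits in two.

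\subsubsection*{What remains open}
Unlike \cite{EP}, we do not resolve the zero set at the reconnection, so we do not obtain the $t^{1/2}$ law for the separation of the vortices. The main remaining question is whether thin vortices reconnect on the time scale of the binormal flow when the bound $O(|\log\ep|)$ is imposed on the total energy in $\RR^3$.

\appendix

\section{Unique continuation for compactly supported solutions}

The following lemma is a variant, for potentials that are unbounded in time, of a classical consequence of Carleman estimates \cite{Isakov}.

\begin{lemma}\label{L.UC}
Let $r\in C(I,L^2(\RR^3))$ be supported in a fixed ball for all $t$ in a compact interval $I$. If $|i\pd_tr+\De r|\leq V(t)|r|$ with $V\in L^2(I)$, then $r=0$.
\end{lemma}

\begin{proof}
After a translation, we may assume that the ball lies in $\{1<|x|<D\}$. Fix an interior time $t_0$ and set $\psi:=|x|^2/2-A(t-t_0)^2$. Let $y$ be smooth and compactly supported in $\{1<|x|<D\}\times I$, vanishing near the ends of $I$, and put $Y:=e^{\mu\psi}y$. Then
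\[
G:=e^{\mu\psi}(i\pd_t+\De)y=L_1Y+L_2Y\,,
\]
where $L_1:=i\pd_t+\De+\mu^2|x|^2$ is symmetric and $L_2:=-\mu(2x\cdot\nabla+3+i\pd_t\psi)$ is antisymmetric. Their commutator is $[L_1,L_2]=-4\mu\De+4\mu^3|x|^2-2\mu A$. For $\mu^2\geq A$ we obtain, in $L^2(\RR^4)$,
\[
\|G\|^2\geq\langle[L_1,L_2]Y,Y\rangle\geq4\mu\|\nabla Y\|^2+2\mu^3\|Y\|^2\,.
\]
The equation for $Y$ also gives
\[
\frac d{dt}\|Y\|_{L^2_x}^2\leq C\|Y\|_{L^2_x}\big(\|G\|_{L^2_x}+\mu\|\nabla Y\|_{L^2_x}+\mu\|Y\|_{L^2_x}\big)\,.
\]
Integrating in time and using the previous bound, we get
\[
\mu^{1/2}\|e^{\mu\psi}y\|_{L^\infty L^2}\leq C\|e^{\mu\psi}(i\pd_t+\De)y\|_{L^2L^2}\,.
\]

By mollification, this applies to $y:=\theta(t)r$, where $\theta$ is a cutoff supported in the interior of $I$ and equal to $1$ near $t_0$. Choose $A$ so large that $\psi\leq0$ wherever $\theta'\neq0$ and $|x|<D$. For large $\mu$ the term containing $V$ is absorbed by the left side. Since $\psi\geq1/2$ on the support of $r(t_0)$, we are left with $e^{\mu/2}\|r(t_0)\|_{L^2}\leq C$. Letting $\mu\to\infty$ gives $r(t_0)=0$.
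\end{proof}

\end{document}
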